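\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Sup}{\mathcal{S}}
\newcommand{\ext}[1]{\langle #1\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\depth}{\mathrm{depth}}

\title{The Complexity of Asynchronous Programs with Identifiers\\
and of Petri Nets with Unordered Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pending task of an asynchronous program usually carries an identifier, such
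as the connection or the request on whose behalf it will run. Identifiers
range over an unbounded set and are only compared for equality.

We determine the complexity of verifying such programs. Safety, termination,
boundedness of the task buffer, and $\omega$-regular model checking are all
complete for double-Ackermann time, $\FF_{\omega\cdot2}$. The same holds for
Petri nets with unordered data. For these nets, coverability was known only to
lie between Ackermann and double-Ackermann time, and termination and
boundedness between Ackermann and hyper-Ackermann time.

The lower bound comes from a program that searches for configurations of a
given net that are far from a target, and uses each one it finds to implement
the zero tests needed to find the next. The upper bound comes from a method for
shortening the loops of a net by reassigning identifiers.

We also consider programs that can allocate identifiers guaranteed to be fresh.
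Allocation leaves the complexity of safety unchanged, but it makes termination
and boundedness complete for hyper-Ackermann time, $\FF_{\omega^\omega}$.
\end{abstract}

\section{Introduction}

An asynchronous program keeps a buffer of pending tasks. A scheduler selects
one of them and runs it to completion, and the task may add further tasks to
the buffer. Ganty and Majumdar~\cite{GM12} showed that, when all data range
over a finite domain, these programs are equivalent to Petri nets. They
deduced that safety, termination, and boundedness of the buffer are
\textsc{expspace}-complete.

Their motivating example, however, is a server whose tasks take a connection as
an argument, with any number of connections in progress. A finite domain cannot
record which pending tasks belong to the same connection. We study the
extension that records exactly this. Each task carries one \emph{identifier}
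from an infinite set, the program has finitely many global registers for
identifiers, and identifiers can be tested for equality.

The corresponding nets are \emph{Petri nets with unordered data}.
Lazi\'c, Newcomb, Ouaknine, Roscoe, and Worrell~\cite{LNORW08} proved that
their coverability, termination, and boundedness problems are decidable and
non-elementary. The complexity of coverability has since been settled for
several \emph{stronger} models. It is $\FF_{\omega^{\omega^\omega}}$-complete
with ordered data~\cite{HSS12}, $\FF_{\omega^\omega}$-complete with whole-place
operations~\cite{RV17}, and $\FF_{\omega\cdot2}$-complete for $\nu$-Petri nets,
which can allocate fresh identifiers~\cite{LS16}. The basic model has remained
open. The best lower bound is Ackermann-hardness, due to Lazi\'c and
Totzke~\cite{LT17}. The best upper bounds we know of are inherited from the
stronger models: $\FF_{\omega\cdot2}$ for coverability and
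$\FF_{\omega^\omega}$ for termination and boundedness. Coverability trees do
not improve on these, since they can have hyper-Ackermannian
size~\cite{HLLLST16}.

We close all three gaps. We also treat \emph{recurrence}, the existence of a
run that uses designated transitions infinitely often, to which model checking
of $\omega$-regular properties reduces.

\begin{theorem}\label{thm:main}
Safety (coverability), termination, boundedness, and recurrence are
$\FF_{\omega\cdot2}$-complete, both for asynchronous programs with identifiers
and for Petri nets with unordered data.
\end{theorem}

\begin{theorem}\label{thm:alloc}
With allocation of fresh identifiers, termination and boundedness are
$\FF_{\omega^\omega}$-complete.
\end{theorem}

The table shows the resulting classification. Every class in it is a
completeness result. In the middle column, only the upper bound for safety was
known.
\begin{center}
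\begin{tabular}{l|ccc}
 & finite data & identifiers & with allocation\\ \hline
safety & \textsc{expspace}~\cite{GM12} & $\FF_{\omega\cdot2}$
  & $\FF_{\omega\cdot2}$~\cite{LS16}\\
termination, boundedness & \textsc{expspace}~\cite{GM12}
  & $\FF_{\omega\cdot2}$ & $\FF_{\omega^\omega}$\\
recurrence & \textsc{expspace}~\cite{Hab97} & $\FF_{\omega\cdot2}$
  & undecidable~\cite{May03,RF11}
\end{tabular}
\end{center}

For the lower bound, the difficulty is that the hardness proof for $\nu$-Petri
nets depends on freshness. Without allocation, a program can make sure that an
identifier is new only by comparing it with \emph{all} identifiers in use. To
know that it has seen them all, it needs a zero test. Lipton~\cite{Lip76}, and
Lazi\'c and Totzke after him, obtain zero tests for large counters from zero
tests for smaller ones, through a fixed hierarchy of gadgets.

We also bootstrap zero tests, but our program finds its gadgets while it runs.
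Take a configuration of an arbitrary net from which a target state can be
reached in $j$ steps and no fewer. We call it a \emph{ruler} of length $j$. If
the program copies the ruler and drives the copy to the target, it must make at
least $j$ steps. An incomplete copy can only need more steps. This forces a
loop to run at least $j$ times, and so gives exact counters with a capacity
proportional to $j$. With these the program has enough space to find a ruler of
length $j+1$ by exhaustive search. Its memory therefore grows for as long as
longer rulers exist. We show that this is long enough to decide coverability
for any given $\nu$-Petri net, and then apply the theorem of Lazi\'c and
Schmitz~\cite{LS16} as a black box.

For the upper bound, we bound the length of a shortest run that ends in a
repeatable loop. As in Rackoff's proof for ordinary nets~\cite{Rac78}, we
shorten the loop by solving a linear system. A loop may involve any number of
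identifiers, and it must have a non-negative effect on each, so the obvious
system has unboundedly many constraints. We cut the history of each identifier
into \emph{episodes} and show that the episodes can be redistributed among
identifiers. After this, boundedly many constraints suffice. We combine this
step with a two-level descent modelled on the ``star-monotone'' chains of
ideals in~\cite{LS16}. The closest earlier work on cyclic behaviour in this
model is the decidability of mutual reachability, due to Kami\'nski and
Lasota~\cite{KL24}. Our proof does not use it.

Two features of~\cite{GM12} are outside our scope. Our handlers are not
recursive, so the upper bounds are claimed only for non-recursive handlers. We
also do not treat fair termination, which requires certain tasks to be absent
from the buffer and is tied to reachability rather than coverability.

\section{Informal Example}

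The following client repeatedly opens a connection and sends one request on it.
It accepts a reply only if the reply belongs to the current connection.
\begin{verbatim}
    global cur;
    connect() { cur = *; post reply(cur); post connect(); }
    reply(y)  { if (y == cur) deliver(); }
    Initially: connect();
\end{verbatim}
One would like at most one reply to be delivered between two calls of
\texttt{connect}. This fails. The assignment \texttt{cur = *} may return any
identifier, as an operating system may reuse a descriptor. An old reply that is
still pending can then be taken for a new one.

The property holds if we write \texttt{cur = new}, where \texttt{new} returns
an identifier that occurs nowhere in the configuration. All pending replies
then become irrelevant at once. Allocation thus acts like the cancellation of
pending tasks studied in~\cite{GM12}, or like a reset arc in a
net~\cite{RF11}. Our results say that this ability adds nothing to the
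complexity of safety, and a great deal to that of termination.

\section{Preliminaries}

\subsection{Basics}

Let $\N_\omega=\N\cup\{\omega\}$, where $\omega$ exceeds every integer and is
unchanged by adding one. Elements of $\N_\omega^d$ are called
\emph{$\omega$-vectors}. Vectors are ordered componentwise. A sequence
$x_0,x_1,\ldots$ in a quasi-order is \emph{bad} if there are no $i<j$ with
$x_i\le x_j$. A \emph{well-quasi-order} has no infinite bad sequence.

\subsection{Fast-growing complexity}

We follow Schmitz~\cite{Sch16}. The fast-growing functions are
\[
F_0(x)=x+1,\qquad F_{\alpha+1}(x)=F_\alpha^{x+1}(x),\qquad
F_\lambda(x)=F_{\lambda(x)}(x),
\]
where superscripts denote iteration. For limit ordinals,
$(\gamma+\omega^{i+1})(x)=\gamma+\omega^i\cdot(x+1)$ and
$\omega^\omega(x)=\omega^{x+1}$. The function $F_3$ eventually exceeds every
elementary function, $F_\omega$ is Ackermann's function, and
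$F_{\omega\cdot2}(x)=F_{\omega+x+1}(x)$.

The class $\FF_\alpha$ consists of the problems decidable in time
$F_\alpha(p(n))$ for some function $p$ of level below $\alpha$. Hardness refers
to reductions of level below $\alpha$. The classes we use are closed under
complement and are unaffected by exponential overheads.

We need the following weak form of the length bounds for Dickson's lemma.

\begin{lemma}[\cite{FFSS11,SS12}]\label{lem:dickson}
There is a constant $\kappa$ with the following property. Let
$\alpha<\omega\cdot2$ and $e\ge1$. Let $v_0,v_1,\ldots$ be a bad sequence in
$\N^e$ in which the entries of $v_i$ are at most $F_\alpha^i(n)$. Then the
sequence has length at most $F_{\alpha+\kappa e}(n+\kappa e)$.
\end{lemma}

\section{Formal Model}

\subsection{Asynchronous programs with identifiers}

Fix a countably infinite set $\A$ of identifiers. A \emph{program} consists of
a finite set of global states, a finite set of handlers, a number $k$ of
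registers, a finite set of rules, and an initial configuration. An
\emph{instance} is a term $h(a)$ with $h$ a handler and $a\in\A$. A
\emph{configuration} consists of a global state, a tuple in $\A^k$, and a finite
multiset of instances, the \emph{task buffer}.

A \emph{rule} has the form $(q,h,\varphi,q',h_1\cdots h_l)$, where
$\varphi(\bar x,y,\bar x',z_1,\ldots,z_l)$ is a Boolean combination of
equalities. Suppose that the state is $q$, the registers hold $\bar a$, an
instance $h(b)$ is pending, and $\varphi(\bar a,b,\bar a',b_1,\ldots,b_l)$
holds. Then the rule can \emph{dispatch} $h(b)$. This removes the instance,
changes the state to $q'$ and the registers to $\bar a'$, and adds
$h_1(b_1),\ldots,h_l(b_l)$ to the buffer. A \emph{run} is a sequence of
dispatches.

In a program \emph{with allocation}, a rule may also declare some of the
variables $\bar x',z_1,\ldots,z_l$ to be new. Their values must not occur in
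the current configuration. Programs have no allocation unless we say so.

\subsection{Pseudocode}

We describe programs by flow charts with nondeterministic jumps and the
instructions
\[
x:=*,\quad \texttt{assume }x=y,\quad \texttt{assume }x\ne y,\quad
\texttt{post }h(x),\quad \texttt{take }h(x),
\]
together with $x:=\texttt{new}$ when allocation is available. The instruction
\texttt{take} removes a pending instance $h(x)$ and blocks if there is none.

The program counter is kept in the global state. A \texttt{take} is a rule that
dispatches $h$ and checks its argument. Every other instruction is a rule for a
special handler that has one pending instance and posts itself again. An
instance is \emph{anonymous} if its argument is a fixed identifier, kept in a
register that never changes.

\subsection{Properties of asynchronous programs}

\begin{definition}
The following questions concern the runs from the initial configuration of a
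given program.
\begin{itemize}
\item \textbf{Safety.} Is a given global state reachable?
\item \textbf{Termination.} Is every run finite?
\item \textbf{Boundedness.} Is there a bound on the size of the task buffer?
\item \textbf{Recurrence.} Given a set of \emph{accepting} rules, does some run
use accepting rules infinitely often?
\end{itemize}
\end{definition}

Checking an $\omega$-regular or linear temporal property of the sequence of
rules reduces to recurrence, by taking a product with a B\"uchi automaton.
Non-termination is the case of recurrence in which all rules are accepting.
Safety reduces to recurrence by adding an accepting loop at the given state.

\section{Petri Net Semantics}

\subsection{Petri nets with unordered data}

A \emph{net} $N$ has a finite set of states, $d\ge1$ places, and a finite set of
transitions
\[
\bigl(q,\,(u_1,v_1),\ldots,(u_r,v_r),\,q'\bigr),\qquad u_i,v_i\in\N^d .
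\]
A \emph{marking} is a map $M\colon\A\to\N^d$ of finite support. Its number of
\emph{tokens} is the sum of all its entries. A \emph{configuration} is a pair
$(q,M)$. States are a convenience and can be encoded by additional places.

A \emph{step} is a transition together with pairwise distinct identifiers
$a_1,\ldots,a_r$. It is enabled at $(q,M)$ if $M(a_i)\ge u_i$ for all $i$. It
changes the state to $q'$ and adds $v_i-u_i$ to $M(a_i)$. We call $v_i-u_i$ its
\emph{effect} on $a_i$. We write nets in unary. Thus the size $|N|\ge2$ bounds
$d$, the numbers of states and transitions, each $r$, and the numbers of tokens
that a step consumes and produces.

In a net \emph{with allocation}, some positions $i$ of a transition are
\emph{fresh}. They have $u_i=0$ and require $M(a_i)=0$. A \emph{$\nu$-Petri
net} is a net with allocation in which every position that is not fresh has
$u_i\neq0$.

The four problems are defined for nets as for programs, with tokens in place
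of instances. Safety is equivalent to the usual coverability problem, since a
transition can consume the marking to be covered.

Write $(q,M)\le(q',M')$ if $q=q'$ and $M(a)\le M'(a)$ for all $a$. Write
$c\sqsubseteq c'$, and say that $c$ \emph{embeds} in $c'$, if $\pi(c)\le c'$
for some permutation $\pi$ of $\A$. Embedding is a well-quasi-order, by the
lemmas of Dickson and Higman. Without allocation, a sequence of steps enabled
at $c$ is enabled at every $c'\ge c$.

\begin{theorem}[Lazi\'c and Schmitz~\cite{LS16}]\label{thm:LS}
Safety for $\nu$-Petri nets is $\FF_{\omega\cdot2}$-complete.
\end{theorem}

\subsection{From programs to nets}

\begin{lemma}\label{lem:translate}
Each of the four problems for programs reduces in exponential time to the same
problem for nets. The same holds for programs and nets with allocation.
\end{lemma}

\begin{proof}
Use one place for each handler and one for each register. The vector $M(a)$
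counts the pending instances with argument $a$, and has entry $1$ for each
register that holds $a$. For each rule, and each partition of its variables
into classes of equal value that satisfies $\varphi$, create a transition with
one position per class. A class with a new variable gives a fresh position; the
partition is discarded if such a class also contains $y$ or a variable of
$\bar x$. Steps of the net correspond to dispatches. The number of tokens is
the size of the buffer plus $k$.
\end{proof}

It therefore suffices to prove lower bounds for programs and upper bounds for
nets.

\section{Model Checking}

There is no allocation in this section, except in the $\nu$-Petri net from
which we reduce.

\subsection{Safety: the lower bound}

Fix a net $V$ with a target state $q_f$, and put $w=|V|$. Let $\dist(c)$ be the
least number of steps from the configuration $c$ to the state $q_f$, or
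$\infty$ if there is no such run. Removing tokens cannot decrease $\dist$. The
sets $\{c:\dist(c)\le j\}$ are upward closed for embedding and increase with
$j$, so they stabilize. Hence there is a largest finite distance, which we call
$\depth(V)$. The maximum ranges over \emph{all} configurations; no initial
configuration is involved.

\begin{definition}
A \emph{ruler of length $j$} is a configuration $c$ of $V$ with $\dist(c)=j$
and at most $wj$ tokens.
\end{definition}

\begin{lemma}\label{lem:ruler}
A ruler of length $j$ exists if and only if $j\le\depth(V)$.
\end{lemma}

\begin{proof}
Let $j\le\depth(V)$. Take a shortest run to $q_f$ from a configuration at
distance $\depth(V)$. The configuration $j$ steps before its end has distance
$j$. Keep only the tokens that these $j$ steps need. There are at most $wj$ of
them, and the distance is still $j$. The converse holds by definition.
\end{proof}

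\paragraph{Zero tests.}
We first show how a ruler gives exact counters.

\begin{construction}\label{con:test}
Fix $K\ge2w$. The program works in stages $j=0,1,\ldots$, and in stage $j$ we
write $B=K(j+1)$. It has the following components, which use disjoint sets of
handlers.
\begin{itemize}
\item Two \emph{stores} and two \emph{workspaces}. Each holds a marking of $V$,
a token being represented by an instance with the same identifier.
\item A fixed number of \emph{counters}. The value of a counter is a number of
anonymous instances.
\item For each counter and each workspace, a \emph{reserve} of anonymous
instances.
\end{itemize}
An instance in a store or a reserve is either \emph{marked} or
\emph{unmarked}, which we represent by using two handlers. Marks are ignored
when we speak of the contents. Outside zero tests, the following invariant
holds.
\begin{enumerate}
\item[(I1)] Each counter or workspace, together with its reserve, has exactly
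$B$ instances.
\item[(I2)] One store is \emph{current}. Its contents, together with a state of
$V$ recorded in the global state, form a ruler of length $j$.
\item[(I3)] One workspace is \emph{current}, and it is empty.
\end{enumerate}
Whenever the program posts to a counter or workspace, it takes an instance from
the corresponding reserve. Whenever it takes from one, it posts to the reserve.
This maintains (I1), also during zero tests.

Let $W$ be the current workspace and $W'$ the other one. For a counter $z$, the
procedure $\mathtt{zero}(z)$ does the following.
\begin{enumerate}
\item Any number of times, take an instance from $W'$.
\item Any number of times, unmark an instance of the current store, of the
reserve of $z$, or of the reserve of $W'$.
\item Any number of times, mark an unmarked instance of the current store and
post a copy of it to $W$.
\item \emph{Pay} once. Starting from the state of the ruler, simulate steps of
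$V$ on $W$ until the state is $q_f$, and pay once before each step. To pay is
to mark $K$ unmarked instances in the reserve of $z$ and $K$ in the reserve of
$W'$.
\item Make $W'$ the current workspace.
\end{enumerate}
A step of $V$ is simulated by guessing identifiers, checking that they are
distinct, and then taking and posting the required instances.
\end{construction}

A test leaves unknown tokens behind in $W$. This is why there are two
workspaces: each test also verifies that the tokens left by the previous test
have been removed.

\begin{lemma}\label{lem:test}
Suppose that (I1)--(I3) hold. Then every execution of $\mathtt{zero}(z)$ is
finite, and some execution completes if and only if $z=0$. Every completed
execution preserves (I1)--(I3), the values of all counters, and the contents of
both stores.
\end{lemma}

\begin{proof}
Each iteration of each of the four loops consumes an instance of a kind that
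this loop does not produce. So all executions are finite. Counters are not
touched, and in stores only the marks change.

Consider a completed execution. By (I3), the contents of $W$ after line~3 are
at most the marking of the ruler. By (I2), line~4 therefore simulates at least
$j$ steps. It marks at least $K(j+1)=B$ instances in each of the two reserves.
By (I1), $z=0$ and $W'$ is empty. So (I3) holds after line~5.

Conversely, suppose that $z=0$. Run the loops in lines~1--3 to exhaustion. Both
reserves then have $B$ unmarked instances, and $W$ holds the marking of the
ruler. Simulate a run of $j$ steps to $q_f$. This needs exactly $j+1$ payments.
The workspace never holds more than $2wj\le B$ instances, so its reserve
suffices.
\end{proof}

We can therefore use counters with values in $\{0,\ldots,B\}$, with increments,
decrements, and exact zero tests. A wrong guess blocks the run. We keep $B$
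itself in a counter. A constant number of counters, read as digits in base $B$,
then represent numbers up to $H=B^e$ for any constant $e\geq1$. With scratch
counters we can copy, compare, and subtract these numbers, and repeat an
instruction a given number of times.

\paragraph{A tape.}
Identifiers turn these counters into a tape with $H$ cells. We use handlers
$\mathtt{lo}$ and $\mathtt{hi}$, and one handler for each tape symbol. Cell
$i$, for $0\le i<H$, is an identifier $a_i$ with
\[
i\text{ instances }\mathtt{lo}(a_i),\qquad
H-1-i\text{ instances }\mathtt{hi}(a_i),
\]
and one instance for its symbol. The $a_i$ are pairwise distinct, and these
handlers have no other instances.

To \emph{fetch} cell $i$, guess an identifier $x$, take $i$ instances
$\mathtt{lo}(x)$ and $H-1-i$ instances $\mathtt{hi}(x)$, and post them again.
The vectors $(i,H-1-i)$ are non-zero and pairwise incomparable. So this
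succeeds exactly when $x=a_i$, and the symbol of the cell can then be read or
replaced.

To \emph{build} the tape, treat $i=0,\ldots,H-1$ in turn. Guess an identifier,
fetch each earlier cell and check that it is different, and post the instances
of a blank cell $i$. To \emph{dismantle} the tape, fetch each cell and take its
instances.

\paragraph{Bootstrapping.}
The tape is large enough to compute the next ruler.

\begin{proposition}\label{prop:boot}
Fix a polynomial-space decision procedure $\mathcal{A}$ whose input is a string
$s$ and a number $j$ in unary. Given $V$, $q_f$, and $s$, one can construct in
exponential time a program with a global state $\mathtt{accept}$ such that:
\begin{enumerate}
\item all runs of the program are finite;
\item $\mathtt{accept}$ is reachable if and only if $\mathcal{A}$ accepts
$(s,j)$ for some $j\le\depth(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
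Up to renaming, a configuration with $t$ tokens is a state and a list of at
most $t$ non-zero vectors. Whether its distance is at most $j$ can be decided
in space polynomial in $t+j+w$, by trying all sequences of at most $j$ steps up
to renaming. So a deterministic machine can find a ruler of length $j+1$, or
report that there is none, in space polynomial in $j+w$. Take $K=2w+|s|$. For a
suitable constant $e$, both this machine and $\mathcal{A}$ then fit on $H=B^e$
cells in stage $j$.

We use Construction~\ref{con:test}. Among the counters are ones that hold $B$,
$j$, and the size of each store. The ruler of length $0$ is $q_f$ with no
tokens, so the initial configuration can be written down directly. In stage
$j$, the store that is not current is initially empty, and the program does the
following.
\begin{enumerate}
\item Build the tape and run $\mathcal{A}$ on $(s,j)$. If it accepts, go to
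$\mathtt{accept}$ and stop.
\item Search for a ruler of length $j+1$. If there is none, stop.
\item Post the tokens of this ruler to the store that is not current. Use the
identifier of cell $i$ for the $i$th vector of the list, and count the tokens.
There are at most $w(j+1)\le B$ of them. Then dismantle the tape.
\item Without performing a zero test, add $K$ instances to every reserve, make
the other store current, and record the state of the new ruler. Update the
counters for $B$ and $j$.
\item Empty the old store, using the counter that holds its size.
\end{enumerate}

The cells have distinct identifiers, so line~3 produces exactly the ruler that
was found. Hence line~4 establishes (I1)--(I3) for stage $j+1$. By
Lemma~\ref{lem:test} and induction, every run follows the computation just
described until it stops or blocks, and some run never blocks. Each stage is
finite. By Lemma~\ref{lem:ruler}, the computation goes through the stages
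$0,\ldots,\depth(V)$ and then stops, unless it accepts first.
\end{proof}

\begin{proposition}\label{prop:lower}
Safety, termination, boundedness, and recurrence are
$\FF_{\omega\cdot2}$-hard for programs.
\end{proposition}

\begin{proof}
Let $N$ be a $\nu$-Petri net with initial configuration $c_0$ and target state
$q_f$. Obtain a net $V$ without allocation by adding a place $\mathtt{flag}$.
Each fresh position becomes an ordinary position that consumes one token from
$\mathtt{flag}$.

Suppose that $N$ reaches $q_f$, and that a shortest run has $t$ steps. We claim
that $t\le\depth(V)$. Extend $c_0$ to a configuration $c$ of $V$ by putting one
flag on each of $t|N|$ unused identifiers. After renaming, the shortest run
allocates only these identifiers, each at most once. So $\dist(c)\le t$.

Now consider any run of $V$ from $c$. An identifier that still has its flag has
no other token, because every position that was not fresh consumes a token from
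an old place. So the identifier is unused in the old places when its flag is
consumed. Erasing the flags therefore gives a run of $N$. Hence $\dist(c)=t$,
which proves the claim.

Let $\mathcal{A}$ decide whether $N$ reaches $q_f$ from $c_0$ in at most $j$
steps. This takes polynomial space. By the claim, the program of
Proposition~\ref{prop:boot} reaches $\mathtt{accept}$ if and only if $N$
reaches $q_f$. Theorem~\ref{thm:LS} gives hardness of safety.

All runs of this program are finite, and every configuration has finitely many
successors up to renaming. By K\"onig's lemma the program is bounded. Now add
at $\mathtt{accept}$ a loop that posts an instance. The new program is
non-terminating if and only if it is unbounded, if and only if
$\mathtt{accept}$ is reachable.
\end{proof}

\subsection{Termination, boundedness, and recurrence: the upper bound}

Fix a net $N$ with $d$ places, and now put $w=|N|$. Safety and non-termination
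reduce to recurrence, so it remains to decide recurrence and unboundedness. We
treat the two together.

A \emph{loop} is a non-empty sequence of steps that returns to its first state
and has a non-negative total effect on every identifier. For recurrence, a loop
is \emph{good} if it uses an accepting transition. For unboundedness, it is
\emph{good} if it increases the number of tokens. A \emph{witness} is a
sequence of steps that ends with a good loop.

\begin{lemma}\label{lem:witness}
The net has a recurrent run from $c$ (respectively, is unbounded from $c$) if
and only if $c$ enables a witness.
\end{lemma}

\begin{proof}
An enabled loop can be repeated forever, which gives one direction.

For the other, we first find a run $c\to^*c_1\xrightarrow{\sigma}c_2$ with
$c_1\sqsubseteq c_2$, such that $\sigma$ uses an accepting transition
(respectively, increases the number of tokens). For recurrence, apply the
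well-quasi-order to the configurations that follow accepting steps. For
unboundedness, K\"onig's lemma gives an infinite run whose configurations are
pairwise different up to renaming. One of them embeds in a later one, which
then has more tokens.

Choose a permutation $\pi$ of finite order $o$ with $\pi(c_1)\le c_2$. Then
$\sigma\,\pi(\sigma)\cdots\pi^{o-1}(\sigma)$ is enabled at $c_1$ and leads to a
configuration at least $\pi^o(c_1)=c_1$. It is a good loop.
\end{proof}

\paragraph{Supplies.}
We shall bound the length of a shortest witness, uniformly over all initial
configurations. It is convenient to allow infinite configurations as well.

A \emph{supply} is a finite non-empty antichain $S\subseteq\N_\omega^d$. Write
${\downarrow}S$ for the set of $\omega$-vectors below some member of $S$, and
$S\le S'$ if ${\downarrow}S\subseteq{\downarrow}S'$. Let $b$ be a finite
multiset of $\omega$-vectors. The \emph{extended configuration} $\ext{q,b,S}$
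has state $q$, one identifier for each member of $b$, and infinitely many
identifiers for each member of $S$. Its \emph{core} consists of the members of
$b$ outside ${\downarrow}S$. Ordinary configurations are the extended
configurations with supply $\{0\}$ and no entry $\omega$.

Steps apply to extended configurations as before. They change only finitely
many vectors, so they preserve the supply. An extended configuration enables a
finite sequence of steps exactly when some ordinary configuration below it
does. Which ordinary configurations embed in $\ext{q,b,S}$ depends only on $q$,
the core, and $S$.

Let $U_\ell$ be the set of extended configurations that enable a witness of
length at most $\ell$, and let $U=\bigcup_\ell U_\ell$. An extended
configuration is \emph{$\ell$-critical} if it lies in $U\setminus U_\ell$. Let
$\Sup_\ell$ be the set of supplies of $\ell$-critical configurations. The sets
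$\Sup_\ell$ decrease with $\ell$, and we want to bound the first $\ell$ for
which $\Sup_\ell$ is empty.

\begin{lemma}\label{lem:supply}
Let $\ell\ge1$, $R=w\ell$, and $\mu(\ell)=R(R+1)^d$.
\begin{enumerate}
\item Replacing all entries that are at least $R$ by $\omega$ does not change
membership in $U_\ell$.
\item Every member of $\Sup_\ell$ lies below a maximal member. The finite
entries of a maximal member are less than $R$.
\item If $S$ is maximal in $\Sup_\ell$, then every $\ell$-critical
configuration with supply $S$ has fewer than $\mu(\ell)$ vectors in its core.
\end{enumerate}
\end{lemma}

\begin{proof}
A sequence of at most $\ell$ steps needs at most $R$ tokens. So membership in
$U_\ell$ depends only on which ordinary configurations with at most $R$ tokens
embed. This proves (1). We call the operation in (1) \emph{rounding}. It only
enlarges a configuration, so it preserves being $\ell$-critical. There are
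finitely many rounded supplies, which proves (2).

For (3), suppose that the core has at least $\mu(\ell)$ vectors, and round it.
Some vector $v\notin{\downarrow}S$ then occurs at least $R$ times. Adding
infinitely many further copies of $v$ lets no new configuration with at most
$R$ tokens embed. The result is $\ell$-critical and has a strictly larger
supply, a contradiction.
\end{proof}

\paragraph{Short loops.}
The next lemma is the main step. It says that, for a maximal supply, there is
no large gap after $\ell$ in the lengths of shortest witnesses. Below,
``sufficiently large'' means larger than a constant that does not depend on
$N$.

\begin{lemma}\label{lem:gap}
Let $\ell\ge w$ be sufficiently large, and let $S$ be maximal in $\Sup_\ell$.
Then some extended configuration with supply $S$ lies in
$U_{F_3(\ell)}\setminus U_\ell$.
\end{lemma}

\begin{proof}
Put $R=w\ell$ and $\mu=\mu(\ell)$. We may assume that no configuration with
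supply $S$ lies in $U_{\ell+1}\setminus U_\ell$. This means that
\begin{equation}\label{eq:closed}
\text{for configurations with supply $S$, lying outside $U_\ell$ is preserved
by steps.}
\end{equation}

\emph{Step 1: a maximal loop.}
Start from an $\ell$-critical configuration with supply $S$, and follow a
witness up to its good loop $\sigma$. Let $p$ be the length of $\sigma$, let
$q_0,\ldots,q_p=q_0$ be its states, and let $X$ be the finite set of
identifiers it uses. For $M\colon X\to\N_\omega^d$, write $\ext{q,M,S}$ for the
configuration that has the vectors $M$ on $X$ and the supply on all other
identifiers. By \eqref{eq:closed}, there is an $M_0$ such that
$\ext{q_0,M_0,S}$ enables $\sigma$ and lies outside $U_\ell$. Choose $M_0$
maximal with these properties. This is possible by rounding.

Let $M_0,\ldots,M_p$ be the assignments along $\sigma$. All configurations
$\ext{q_t,M_t,S}$ are $\ell$-critical, by \eqref{eq:closed} and because
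$\sigma$ can be repeated. Since $M_p\ge M_0$, maximality gives $M_p=M_0$.
Moreover, each $M_t$ is maximal subject to $\ext{q_t,M_t,S}\notin U_\ell$.
Indeed, from a strictly larger assignment, the rest of $\sigma$ would lead to
an assignment strictly larger than $M_0$, still outside $U_\ell$. This has
three consequences.
\begin{itemize}
\item The finite entries of $M_t$ are less than $R$, by rounding.
\item If $M_t(a)\le s$ with $s\in S$, then $M_t(a)=s$, since raising $M_t(a)$
to $s$ does not change the core.
\item Fewer than $\mu$ identifiers $a\in X$ have $M_t(a)\notin S$, by
Lemma~\ref{lem:supply}(3).
\end{itemize}

\emph{Step 2: a finite graph.}
Repeat $\sigma$ periodically in both directions. Call $a\in X$ \emph{parked} at
time $t$ if $M_t(a)\in S$. Call $a$ \emph{permanent} if it is never parked.
There are fewer than $\mu$ permanent identifiers.

The steps that involve any other identifier $a$ fall into \emph{episodes}. An
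episode starts with a step that involves $a$ while it is parked. It ends with
the first step, possibly the same one, after which $a$ is parked again. The
vectors of $a$ before and after the episode are its \emph{origin} and its
\emph{destination}. Both belong to $S$. Join two members of $S$ if they are the
origin and destination of an episode, and call the connected components
\emph{classes}. All episodes of one identifier belong to the same class,
because the destination of each is the origin of the next.

The \emph{summary} at time $t$ consists of the state, the vectors of the
permanent identifiers, and a list of the episodes in progress. The list is
ordered by starting time, oldest first, and ties are broken by the position in
the transition. For each episode it gives the origin and the current vector,
but not the identifier. The summaries are periodic in $t$.

Let $\Gamma$ be the directed graph of the summaries and the steps between them
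that occur. An edge is labelled by its transition and by what each position of
the transition is applied to: a permanent identifier, an entry of the list, or
a member of $S$ from which an episode starts. An edge thus determines which
episodes start and end, with their origins and destinations. By Step~1, the
size of $\Gamma$ is bounded by an elementary function of $\ell$, and so is the
size of $S$.

\emph{Step 3: a short closed walk.}
Give each edge the following weights:
\begin{itemize}
\item for each $s\in S$, the number of episodes that it ends at $s$ minus the
number that it starts at $s$;
\item for each permanent identifier, its effect on that identifier, in $\Z^d$;
\item for each class, the sum of its effects on the episodes of that class, in
$\Z^d$.
\end{itemize}
The loop $\sigma$ gives a closed walk that uses every edge. Its total weights of
the first kind are zero, because $M_p=M_0$. Those of the second and third kinds
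are non-negative, because each is a sum of total effects on identifiers. In the
case of unboundedness, the entries of the latter weights have a positive sum.

Together with flow conservation, these conditions form a linear system in the
numbers of uses of the edges, all required to be at least $1$. The system has
elementary size and is solvable. So it has a solution of elementary
size~\cite{Pap81}. By Euler's theorem, there is a closed walk $\tau$ of
elementary length that starts at the summary of time $0$, uses every edge, and
satisfies the same conditions on the weights.

\emph{Step 4: assigning identifiers.}
Repeat $\tau$ in both directions, and number the periods by $\Z$. Following the
entries of the list along this walk defines its episodes.

We first check that they are short. If the list is always empty, each episode
is a single step. Otherwise $\Gamma$ has an edge that ends the episode at the
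head of the list, since every episode of $\sigma$ ends. This edge occurs in
every period of $\tau$. It moves all remaining entries forward, and no edge
moves an entry backward. The list has fewer than $\mu$ entries, so no entry
stays in it for $\mu$ full periods. Hence every episode has a start and an end,
and one that starts in period $y$ ends by period $y+\mu$.

Regard the episodes that start in period $0$ as arcs on $S$, from origin to
destination. Every episode is a shift of exactly one of them. By the weights of
the first kind, each vertex has equally many incoming and outgoing arcs. Since
$\tau$ uses the same edges as $\sigma$, the connected components are again the
classes. So the arcs of each class that has any can be arranged in an Euler
circuit $f_1,\ldots,f_n$.

Let $T$ be $\mu+1$ times the total number of arcs, or $1$ if there are no arcs.
For each such circuit take $T$ new identifiers $a_0,\ldots,a_{T-1}$. For
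$1\le y\le n$, assign to $a_i$ those shifts of $f_y$ that start in a period
congruent to
\[
i+y(\mu+1)\pmod T .
\]
Every episode is assigned to exactly one identifier. The episodes of one
identifier start at least $\mu+1$ periods apart, so they do not overlap. In
particular, each step is applied to distinct identifiers. The episodes of one
identifier also follow the circuit, so the destination of each is the origin
of the next. Permanent identifiers are kept as they are.

The periods $0,\ldots,T-1$ now form a sequence $\sigma'$ of steps of $N$.
Consider the following configuration with state $q_0$ and supply $S$. A
permanent identifier, or one whose episode is in progress at time $0$, has the
vector given by the summary. Every other $a_i$ has the origin of its next
episode. From this configuration the vectors evolve as the walk prescribes, so
$\sigma'$ is enabled. The configuration has the same core as
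$\ext{q_0,M_0,S}$, so it lies outside $U_\ell$.

During $T$ periods, $a_i$ performs each step of each of $f_1,\ldots,f_n$
exactly once. The effect of $\sigma'$ on $a_i$ is therefore the weight of
$\tau$ for its class. The effect on a permanent identifier is $T$ times its
weight. All of these are non-negative, so $\sigma'$ is a loop. It uses the same
transitions as $\sigma$, and in the case of unboundedness it increases the
number of tokens. So it is good. Its length $T|\tau|$ is elementary in $\ell$,
hence at most $F_3(\ell)$.
\end{proof}

\paragraph{The descent.}
We now apply Lemma~\ref{lem:dickson} twice, first to cores and then to
supplies.

\begin{lemma}\label{lem:inner}
Let $n\ge w$ be sufficiently large. If $S$ is maximal in $\Sup_n$, then
$S\notin\Sup_{F_{\omega+1}(n)}$.
\end{lemma}

\begin{proof}
Put $\ell_i=F_3^i(n)$, and suppose that $S\in\Sup_{\ell_i}$ for all $i<L$. Then
$S$ is maximal in each of these sets. Lemma~\ref{lem:gap} gives configurations
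\[
\ext{q_i,b_i,S}\in U_{\ell_{i+1}}\setminus U_{\ell_i}\qquad(i<L).
\]
Reduce $b_i$ to the tokens that a witness of length at most $\ell_{i+1}$ needs,
and then to its core. The displayed condition still holds. The entries of $b_i$
are now finite and at most $w\ell_{i+1}\le\ell_{i+2}$. These configurations are
$n$-critical, so each $b_i$ has fewer than $\mu(n)$ vectors by
Lemma~\ref{lem:supply}(3).

Encode $(q_i,b_i)$ by a vector $v_i$ of dimension $e=d\mu(n)+2$. List the
vectors of $b_i$, pad with zeros, and append $(y,w-y)$, where $y$ is the number
of the state. Suppose that $v_i\le v_j$ with $i<j$. Then $\ext{q_j,b_j,S}$
would lie in $U_{\ell_{i+1}}\subseteq U_{\ell_j}$, which is false. So the
sequence is bad, and Lemma~\ref{lem:dickson} gives
$L\le L_0$, where $L_0=F_{3+\kappa e}(\ell_2+\kappa e)$.

Hence $S\notin\Sup_{\ell_{L_0}}$. As $e$ is elementary in $n$, the number
$\ell_{L_0}$ is bounded by a constant number of applications of $F_\omega$ to
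$n$. For sufficiently large $n$ it is at most $F_{\omega+1}(n)$.
\end{proof}

\begin{proposition}\label{prop:upper}
If a configuration of $N$ enables a witness, then it enables one of length at
most $F_{\omega+O(d)}(O(|N|))$.
\end{proposition}

\begin{proof}
Let $n_0$ be the maximum of $w$ and a sufficiently large constant, and put
$n_i=F_{\omega+1}^i(n_0)$. Suppose that $\Sup_{n_L}$ is not empty. Choose a
maximal $S_L\in\Sup_{n_L}$. For $i=L-1,\ldots,0$, choose a maximal
$S_i\in\Sup_{n_i}$ above $S_{i+1}$. By Lemma~\ref{lem:inner},
$S_i\notin\Sup_{n_{i+1}}$. Thus
\[
S_0>S_1>\cdots>S_L .
\]

For each $i<L$, take a member of $S_i$ outside ${\downarrow}S_{i+1}$, and
replace its entries $\omega$ by $wn_{i+1}$. By Lemma~\ref{lem:supply}(2), the
result $v_i\in\N^d$ lies in ${\downarrow}S_i\setminus{\downarrow}S_{i+1}$, and
its entries are at most $wn_{i+1}\le n_{i+2}$. If $i<j$, then
$v_j\in{\downarrow}S_{i+1}$, so $v_i\not\le v_j$. Lemma~\ref{lem:dickson} gives
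$L\le L_1$, where $L_1=F_{\omega+1+\kappa d}(n_2+\kappa d)$.

Hence $\Sup_\ell$ is empty for $\ell=n_{L_1+1}$. This means that $U=U_\ell$,
and $\ell$ satisfies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:witness} and Proposition~\ref{prop:upper}, recurrence and
boundedness for nets are decided by trying all runs of length
$F_{\omega\cdot2}(O(|N|))$, up to renaming. So all four problems for nets are
in $\FF_{\omega\cdot2}$. They are hard for programs by
Proposition~\ref{prop:lower}. Lemma~\ref{lem:translate} carries the upper
bounds to programs and the lower bounds to nets.
\end{proof}

\section{Extensions: Asynchronous Programs with Allocation}

Lemmas~\ref{lem:witness} and~\ref{lem:gap} both reuse identifiers, which
allocation forbids. We now show that the upper bound itself fails with
allocation.

\begin{proof}[Proof of Theorem~\ref{thm:alloc}]
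\emph{Upper bound.}
This part is standard. Nets with allocation are strictly monotone for
embedding. Explore all runs up to renaming, and stop each at the first
configuration in which an earlier one embeds. The net is non-terminating if and
only if some run is stopped in this way. It is unbounded if and only if this
happens with an increase in the number of tokens~\cite{FS01,RF11}.
Rosa-Velardo~\cite{RV17} showed that a bad sequence of finite multisets over
$\N^d$, whose sizes start at $n$ or less and grow by at most $n$ per step, has
length at most $F_{\omega^\omega}(p(n+d))$ for a primitive recursive $p$. This
bounds the exploration.

\emph{Lower bound.}
Take a language in $\FF_{\omega^\omega}$. From an input we can compute, by a
reduction of level below $\omega^\omega$, a number $x$ and a counter machine
with zero tests that starts with all counters at zero. If the input is in the
language, the machine accepts within $\frac12F_{\omega^\omega}(x)$ steps.
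Otherwise it never accepts. We build a program with two phases. The first
produces a budget, and the second spends it on repeated simulations of the
machine. The second phase follows Mayr's method for lossy counter
machines~\cite{May03}.

In the first phase, the program maintains a number $n$, represented by $n+1$
anonymous instances, and a multiset of vectors in $\N^{x+2}$. A vector is
represented by an identifier $a$ with one instance $\mathtt{alive}(a)$, and
with one handler for each coordinate. Write $e_i$ for the unit vectors.
Initially $n=x$ and the only vector is $e_{x+2}$. The program repeatedly
chooses a live vector $v$ and makes one of three moves.
\begin{enumerate}
\item[(a)] Delete $v$ and increase $n$ by $1$.
\item[(b)] If $v_1>0$, replace $v$ by at most $n+1$ vectors, each at most
$v-e_1$.
\item[(c)] If $v_i>0$ and $i>1$, replace $v$ by $v-e_i+y\,e_{i-1}$ for some
$y\le n+1$.
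\end{enumerate}

No move needs a zero test. To repeat something at most $n+1$ times, first
unmark any number of the instances that represent $n$, and then mark one for
each repetition. A vector is deleted by taking its $\mathtt{alive}$ instance.
For (b), delete $v$ and take one instance of its first coordinate. Then, for
each new vector, allocate an identifier, unmark any number of the remaining
instances of $v$, mark and copy any number of them, and post $\mathtt{alive}$.
Move (c) is done in place. Every execution of a move is finite, and every
outcome described in (a)--(c) is possible.

Associate with $v$ the ordinal
$\beta(v)=\omega^{x+1}v_{x+2}+\cdots+\omega v_2+v_1$. Each move replaces one
ordinal by finitely many smaller ones. So every sequence of moves is finite.
Now treat the multiset as a stack, make the largest choices, and always use the
least non-zero coordinate of the top vector, applying (a) only to the zero
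vector. The three moves are then the three defining equations of
$F_{\beta(v)}$. This execution ends with
$n=F_{\omega^{x+1}}(x)=F_{\omega^\omega}(x)$.

Between moves, the program may enter the second phase. This phase has a
register for each counter of the machine, one for a \emph{clock}, and one for
the \emph{budget}, all initialized by allocation. The value attached to a
register $y$ is the number of pending instances $\mathtt{unit}(y)$. The program
first converts any number of the instances for $n$ into units of the budget. It
then performs \emph{rounds}, each of which simulates the machine from its
initial state.
\begin{itemize}
\item Every simulated step moves one unit from the budget to the clock.
\item An increment moves one unit from the budget to the counter, and a
decrement moves one back.
\item The zero branch of a test on the counter of register $y$ executes
$y:=\texttt{new}$. Any units of that counter are lost.
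\item On acceptance, the program moves any number of units from the counters
and the clock to the budget. It allocates new identifiers for the counters and
the clock, posts one instance that is never taken, and starts the next round.
\end{itemize}

Suppose that the machine accepts. The budget $F_{\omega^\omega}(x)$ then
suffices for a round without losses, and this round can be repeated forever. So
the program is non-terminating and unbounded.

Conversely, consider an infinite run. It enters the second phase. The total
number of units attached to the registers never increases during the rounds.
Because of the clock, every round is finite. So there are infinitely many
rounds, and one of them loses no units. That round starts with all counters at
zero, takes zero branches only on counters that are zero, and ends in
acceptance. Hence the machine accepts. If the machine does not accept, the
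program therefore terminates, and it is bounded by K\"onig's lemma.
\end{proof}

\begin{remark}
Replace the first phase by a loop that guesses an arbitrary budget, and make
the rule that starts a new round accepting. The program then has a recurrent
run if and only if the machine accepts. This is the known
argument~\cite{May03,RF11} for the undecidability of recurrence with
allocation. By Theorem~\ref{thm:main}, it cannot be carried out without
allocation.
\end{remark}

\section{Conclusion}

With finite data, safety, termination, and boundedness of asynchronous programs
have the same complexity~\cite{GM12}. This remains true when tasks carry
identifiers, and the common complexity rises from exponential space to
double-Ackermann time. Allocation separates the problems. Safety stays where it
is, termination and boundedness become hyper-Ackermannian, and recurrence
becomes undecidable.

Proposition~\ref{prop:boot} may be useful for other models. It turns the number
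of iterations of backward search, which is $\depth(V)$, into a lower bound for
the decision problem, and hence for every algorithm.

Two questions remain. The first is whether the upper bounds extend to recursive
handlers. The second concerns boundedness of a single place, which is decidable
through coverability trees~\cite{HLLLST16}. The proof of
Proposition~\ref{prop:lower} shows that it is $\FF_{\omega\cdot2}$-hard, but a
witness may need several loops, and our upper bound does not cover it.

\begin{thebibliography}{99}

\bibitem{FFSS11}
D.~Figueira, S.~Figueira, S.~Schmitz, and Ph.~Schnoebelen.
Ackermannian and primitive-recursive bounds with Dickson's lemma.
In \emph{Proc.\ LICS}, 2011.

\bibitem{FS01}
A.~Finkel and Ph.~Schnoebelen.
Well-structured transition systems everywhere!
\emph{Theoretical Computer Science} 256, 2001.

\bibitem{GM12}
P.~Ganty and R.~Majumdar.
Algorithmic verification of asynchronous programs.
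\emph{ACM TOPLAS} 34(1), 2012. arXiv:1011.0551.

\bibitem{Hab97}
P.~Habermehl.
On the complexity of the linear-time $\mu$-calculus for Petri nets.
In \emph{Proc.\ ICATPN}, 1997.

\bibitem{HSS12}
S.~Haddad, S.~Schmitz, and Ph.~Schnoebelen.
The ordinal-recursive complexity of timed-arc Petri nets, data nets, and other
enriched nets. In \emph{Proc.\ LICS}, 2012.

\bibitem{HLLLST16}
P.~Hofman, S.~Lasota, R.~Lazi\'c, J.~Leroux, S.~Schmitz, and P.~Totzke.
Coverability trees for Petri nets with unordered data.
In \emph{Proc.\ FoSSaCS}, 2016.

\bibitem{KL24}
{\L}.~Kami\'nski and S.~Lasota.
Bi-reachability in Petri nets with data.
In \emph{Proc.\ CONCUR}, 2024.

\bibitem{LNORW08}
R.~Lazi\'c, T.~Newcomb, J.~Ouaknine, A.~W.~Roscoe, and J.~Worrell.
Nets with tokens which carry data.
\emph{Fundamenta Informaticae} 88(3), 2008.

\bibitem{LS16}
R.~Lazi\'c and S.~Schmitz.
The complexity of coverability in $\nu$-Petri nets.
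In \emph{Proc.\ LICS}, 2016.

\bibitem{LT17}
R.~Lazi\'c and P.~Totzke.
What makes Petri nets harder to verify: stack or data?
In \emph{Concurrency, Security, and Puzzles}, LNCS 10160, 2017.

\bibitem{Lip76}
R.~J.~Lipton.
The reachability problem requires exponential space.
Technical Report 62, Yale University, 1976.

\bibitem{May03}
R.~Mayr.
Undecidable problems in unreliable computations.
\emph{Theoretical Computer Science} 297, 2003.

\bibitem{Pap81}
C.~H.~Papadimitriou.
On the complexity of integer programming.
\emph{Journal of the ACM} 28(4), 1981.

\bibitem{Rac78}
C.~Rackoff.
The covering and boundedness problems for vector addition systems.
\emph{Theoretical Computer Science} 6(2), 1978.

\bibitem{RV17}
F.~Rosa-Velardo.
Ordinal recursive complexity of unordered data nets.
\emph{Information and Computation} 254, 2017.

\bibitem{RF11}
F.~Rosa-Velardo and D.~de Frutos-Escrig.
Decidability and complexity of Petri nets with unordered data.
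\emph{Theoretical Computer Science} 412(34), 2011.

\bibitem{Sch16}
S.~Schmitz.
Complexity hierarchies beyond elementary.
\emph{ACM Transactions on Computation Theory} 8(1), 2016.

\bibitem{SS12}
S.~Schmitz and Ph.~Schnoebelen.
\emph{Algorithmic Aspects of WQO Theory}. Lecture notes, 2012.

\end{thebibliography}

\end{document}
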